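\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,bm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bu}{\bm u}
\newcommand{\bv}{\bm v}
\newcommand{\bw}{\bm w}
\newcommand{\bx}{\bm x}
\newcommand{\bz}{\bm z}
\newcommand{\bo}{\bm o}
\newcommand{\hF}{\widehat F}
\newcommand{\tE}{\widetilde E}
\newcommand{\dd}{\,\mathrm d}
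\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Prevalence of the periodicity of hyperbolic Mather measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a smooth Tonelli Lagrangian on a closed manifold of any dimension, and let $6\le k\le\infty$. We prove that for a prevalent potential $f\in C^k$, the Lagrangian $L-f$ has a unique Mather measure, and that this measure either is carried by a hyperbolic periodic orbit or equilibrium, or has a nontrivial zero Lyapunov exponent. Nothing is assumed about the flow. Thus aperiodic hyperbolic minimizers, uniformly hyperbolic or not, occur with probability zero. This gives the Hunt--Ott conjecture in the setting of Ma\~n\'e's conjecture, apart from the case of zero exponents, which KAM theory does not allow one to discard.
\end{abstract}

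\maketitle
\tableofcontents

\section{Introduction}

This article shows that, with probability one, the action-minimizing measure of a smooth Lagrangian system is periodic as soon as it is hyperbolic.

Two conjectures of the 1990s predict that optimal motions are typically periodic. Hunt and Ott \cite{HO96} expected the time average of a smooth function over a chaotic system to be maximized on a periodic orbit, for Lebesgue almost every value of the parameters of the function. Ma\~n\'e \cite{Ma96,Ma97} expected the action of a Tonelli Lagrangian to be minimized on a hyperbolic periodic orbit or equilibrium, once a generic smooth potential is added. Hao, Koval, and Li \cite{HKL26} recently proved the first conjecture for Lipschitz potentials on subshifts of finite type. We prove a probabilistic statement in the setting of the second. Here the potentials are smooth, they change the dynamics, and no hyperbolic structure is given in advance.

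\begin{theorem}\label{thm:main}
Let $L$ be a $C^\infty$ Tonelli Lagrangian on a closed connected manifold $M$ of dimension $d\ge2$, and let $k\in\{6,7,\dots,\infty\}$. For a prevalent $f\in C^k(M)$, the Lagrangian $L-f$ has a unique Mather measure $\mu$, and exactly one of the following holds:
\begin{enumerate}
\item[(i)] $f$ has the locking property;
\item[(ii)] $\mu$ is not hyperbolic.
\end{enumerate}
\end{theorem}

We say that $f$ has the \emph{locking property} if the Ma\~n\'e set of $L-f$ is a single hyperbolic equilibrium, or a single periodic orbit that is hyperbolic in its energy level. The continuation of this orbit then carries the unique Mather measure of every $C^2$-close potential. An ergodic measure on $TM$ is \emph{hyperbolic} if it sits on a hyperbolic equilibrium, or if it does not sit on an equilibrium and its Lyapunov exponent $0$ has the least possible multiplicity, namely two. A subset of $C^k(M)$ is \emph{prevalent} \cite{HSY92} if its complement lies in a Borel set all of whose translates are null for one compactly supported probability measure.

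The theorem also applies to finite-dimensional families, as in the original formulation of Hunt and Ott. Let $\eta_c$ be smooth closed $1$-forms representing the classes $c\in H^1(M,\R)$ and depending linearly on $c$.

\begin{cor}\label{cor:main}
Let $6\le k<\infty$. For a prevalent $f\in C^k(M)$, the conclusion of Theorem~\ref{thm:main} holds for $L-\eta_c-f$ for Lebesgue almost every $c$. If $L=\frac12|v|^2$ for a metric of negative curvature, then for a prevalent $f$ there is $R$ such that the locking property holds for an open set of full measure in $\{\|c\|>R\}$.
\end{cor}

Alternative (ii) cannot be removed. For the flat torus and any sufficiently small smooth $f$, a set of classes of positive measure has a KAM torus as its Mather set \cite{Po82}. We do not describe the measures in alternative (ii), and Theorem~\ref{thm:main} does not decide Ma\~n\'e's conjecture. We have not tried to optimize the number $6$.

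\subsection{Setting and terminology}
Let $\pi\colon TM\to M$ be the projection. Functions on $M$ are also regarded as functions on $TM$. A compactly supported probability measure $\nu$ on $TM$ is \emph{closed} if $\int \mathrm d\varphi(q)v\dd\nu(q,v)=0$ for all $\varphi\in C^1(M)$. The \emph{critical value} is
\[
\beta(f)=\max\Bigl\{\int(f-L)\dd\nu:\ \nu\text{ closed}\Bigr\}.
\]
It is a convex function of $f$. The maximizers are the \emph{Mather measures}. They are invariant under the Euler--Lagrange flow $\Phi^t$ of $L-f$.

One example is close to the motivation of Hunt and Ott, which was the control of chaos. Let $Z$ be any smooth vector field and $L=\frac{\Theta}{2}|v-Z(q)|^2$ with $\Theta>0$. Then $\beta(f)$ is the best average of $f$ obtainable by steering the system $\dot q=Z(q)$, after a quadratic price for the steering is deducted.

\subsection{Previous results}
For a fixed uniformly hyperbolic map, the topological form of the conjecture \cite{YH99} was proved for Lipschitz potentials by Contreras \cite{Co16} and by Huang, Lian, Ma, Xu, and Zhang \cite{HLMXZ25}. Prevalence was obtained on shift spaces by Bochi and Zhang \cite{BZ16}, by Ding, Li, and Zhang \cite{DLZ24}, and in the Lipschitz class in \cite{HKL26}. Gao, Shen, and Zhang \cite{GSZ25} treated smooth and analytic potentials over analytic expanding maps of the circle.

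For Lagrangians, Ma\~n\'e \cite{Ma96} proved generic uniqueness of the Mather measure. Contreras \cite{Co24a} showed that a uniformly hyperbolic Ma\~n\'e set can be turned into a periodic orbit by a $C^2$-small potential. With the work of Contreras, Figalli, and Rifford \cite{CFR15}, this proves Ma\~n\'e's conjecture on surfaces in the $C^2$ topology. In the $C^k$ topology, generic uniformly hyperbolic Ma\~n\'e sets have zero entropy \cite{Co24b}. Massart \cite{Mas09} showed that the direct closing argument fails for $k\ge4$. On the probabilistic side, Shi and Xue \cite{SX26} proved Aubry's completeness conjecture for twist maps with uniformly hyperbolic minimal sets. A hyperbolic Mather measure need not have uniformly hyperbolic support, already for twist maps \cite{JF26}. Theorem~\ref{thm:main} is probabilistic, holds in every dimension and up to $C^\infty$, and needs no uniformity.

\subsection{Idea of the proof}
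Closing a gap of size $\delta$ costs about $\delta^2$ in action, while a $C^k$-bounded bump of width $\delta$ has height $\delta^k$. So we never try to make a given periodic orbit optimal. We assume that $\mu$ is hyperbolic and aperiodic, and show that $f$ must then satisfy infinitely many improbable coincidences.

\subsubsection{From a hyperbolic measure to a hyperbolic set -- Section~\ref{sec:red}}
By convexity of $\beta$, almost surely all $\delta$-pseudo-orbits in the Aubry set equidistribute up to a power of $\delta$. We call this Property~\textbf A. It forces $\supp\mu$ to have a Cantor cross-section, on which all fine closed pseudo-orbits have \emph{exactly} the same frequencies. From this we derive a linear bound on recurrence, and then uniform hyperbolicity. The comparison of two orbit segments with the same ends is inspired by the concentration argument of \cite{HKL26} and by the counting lemma of Bressaud and Quas \cite{BQ07}. The last step resembles the use of Boshernitzan's condition in \cite{DL06}.

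\subsubsection{Polygons -- Section~\ref{sec:poly}}
Exact frequencies force the support to contain \emph{polygons} at arbitrarily large scales. The simplest one consists of four words $\bu\bw\bv$, $\bu'\bw\bv$, $\bu\bw\bv'$, $\bu'\bw\bv'$ with long arms $\bu,\bu',\bv,\bv'$. We find them using bispecial words (cf.\ \cite{Ca97}). All four words minimize, so the alternating sum of their actions is abnormally small. Related configurations are excluded by geometry in \cite{BR16} and by transversality in \cite{GSZ25}.

\subsubsection{Second-order transversality -- Sections~\ref{sec:model}--\ref{sec:ii}}
In higher dimensions the first derivative of this sum with respect to $f$ may be small too, because the orbits may differ only in strongly contracted directions. We use the second derivative. One perturbation pushes the orbits with a given past, and another pushes those with a given future. The two interact through the Green function of the second variation, which decays at the slowest hyperbolic rate. This rate also bounds the derivatives of the sum from above, so a Borel--Cantelli argument applies.

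\section{Preliminaries}\label{sec:prelim}

The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Aubry and Ma\~n\'e sets}
We use the following standard facts; see \cite{Mat91,Ma97,CDI97,CP02,FS04}.
\begin{enumerate}
\item[(F1)] The Aubry set $\cA\subset TM$ of $L-f$ is compact, invariant, and chain recurrent. The Mather measures are the invariant probability measures carried by $\cA$. The map $\pi|_{\cA}$ is a bi-Lipschitz embedding.
\item[(F2)] There is a Lipschitz function $u$ on $M$ such that
\[
u(q(t_1))-u(q(t_0))\le\int_{t_0}^{t_1}(L-f+\beta(f))(q,\dot q)\dd t
\]
for every piecewise $C^1$ curve, with equality along the orbits of $\cA$.
\item[(F3)] The Ma\~n\'e set contains $\cA$ and lies in the zero energy level of $L-f+\beta(f)$. It equals $\cA$ if the Mather measure is unique. It depends upper semicontinuously on $f\in C^2(M)$ and on the cohomology class.
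\end{enumerate}
By (F3) and the persistence of hyperbolic orbits, the locking property is open.

\subsection{Hilbert bricks}\label{subs:brick}
Fix a finite $k\ge6$ and an orthonormal basis of Laplace eigenfunctions on $M$. Multiply the $i$-th one by $c\,i^{-C}$, so that the resulting functions $e_i$ satisfy $\sum_i\|e_i\|_{C^k}\le2^{-k}$. By Weyl's law there is $p\ge k$ such that every $\varphi\in C^p(M)$ has an expansion
\begin{equation}\label{eq:expand}
\varphi=\sum_ic_ie_i,\qquad \sum_ii^4|c_i|\le C\|\varphi\|_{C^p}.
\end{equation}
Let $\nu_k$ be the law of $\sum_it_ie_i$, where the $t_i$ are independent and uniform on $[-1,1]$. It has compact support in $C^k(M)$ and does not depend on $L$. The words \emph{almost surely} refer to $f=f_0+\sum_it_ie_i$, where $f_0\in C^6(M)$ is fixed and arbitrary.

\subsection{Equidistribution of pseudo-orbits}
A \emph{$(\delta,\tau)$-pseudo-orbit} is an infinite sequence of orbit segments in $\cA$, each of duration at least $\tau$, and each starting within $\delta$ of the end of the previous one.

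\begin{definition}
A potential $f$ has \emph{Property~\textbf A} if its Mather measure $\mu$ is unique and there is $a>0$ for which the following holds. For every $(\delta,\tau)$-pseudo-orbit and every Lipschitz function $\psi$ on $\cA$, all limit points of the time averages of $\psi$ lie within $C_\tau\delta^a\|\psi\|_{\Lip}$ of $\int\psi\dd\mu$.
\end{definition}

Here $\|\cdot\|_{\Lip}$ includes the supremum norm, and $C_\tau$ depends only on $f$ and $\tau$.

\begin{prop}\label{prop:A}
Property~\textbf A holds almost surely.
\end{prop}

\begin{proof}
As a function of $t_i\in\R$ alone, $\beta(f)$ is convex and $1$-Lipschitz. Its second derivative is a measure of mass at most $2$. By the Hardy--Littlewood inequality, the maximal function of this measure is finite almost everywhere, and exceeds $i^2$ on a set of length at most $C/i^2$. By the Borel--Cantelli lemma, almost surely there is $C_f$ with
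\[
\beta(f+se_i)+\beta(f-se_i)-2\beta(f)\le C_fi^2s^2\qquad(i\in\N,\ s\in\R).
\]
Let $\mu$ be a Mather measure, let $\nu$ be closed, and put $\Delta=\beta(f)-\int(f-L)\dd\nu$. Testing the first term with $\nu$ and the second with $\mu$ gives $s\int e_i\dd(\nu-\mu)\le\Delta+C_fi^2s^2$. Optimizing in $s$ and using \eqref{eq:expand}, we get $|\int\varphi\dd(\nu-\mu)|\le C\sqrt\Delta\,\|\varphi\|_{C^p}$. By mollification,
\begin{equation}\label{eq:loj}
\Bigl|\int\varphi\dd(\nu-\mu)\Bigr|\le C\Delta^{1/(2p)}\|\varphi\|_{\Lip}\qquad(\varphi\in\Lip(M)).
\end{equation}
With $\Delta=0$ and (F1), this gives uniqueness.

Project a $(\delta,\tau)$-pseudo-orbit to $M$ and fill its jumps with unit speed geodesics. The geodesics take a fraction $O(\delta/\tau)$ of the time. Any limit $\nu$ of the empirical measures of this curve is closed, and $\Delta\le C\delta/\tau$ by (F2). By (F1), $\psi$ is the restriction of some $\varphi\in\Lip(M)$ of comparable norm. Now \eqref{eq:loj} applies.
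\end{proof}

\section{Reduction to uniform hyperbolicity}\label{sec:red}

In this section and the next, we assume:
\begin{equation}\label{eq:standing}
\parbox{0.85\textwidth}{$f\in C^6(M)$ has Property~\textbf A, the measure $\mu$ is hyperbolic, and $K=\supp\mu$ is neither a periodic orbit nor an equilibrium.}
\end{equation}
By (F1), the flow on $K$ is uniquely ergodic, hence minimal. It projects to the flow of a Lipschitz vector field on $\pi(K)$, so no velocity in $K$ vanishes.

Fix a finite atlas of $M$. A \emph{rational hyperplane} is an affine hyperplane with rational coefficients in one of its charts. A \emph{section} is a nonempty compact set $X=K\cap\pi^{-1}(S)$, where $S$ is a finite disjoint union of open pieces of rational hyperplanes that $K$ crosses transversally. The return map $T$ extends to a $C^5$ symplectic map near $X$, on the part of the energy level lying over $S$. Its unique invariant probability measure $m$ on $X$ has full support and no zero exponent. Let $\chi$ be its smallest positive exponent.

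\begin{theorem}\label{thm:red}
There are sections with arbitrarily short return times. Every section $X$ is a uniformly hyperbolic Cantor set for $T$. Identify it with a subshift by means of a fine clopen partition, and call the words of this subshift \emph{allowed}. Then there are integers $\lambda_1,C_1$ and an infinite set $\cS\subset\N$ with the following properties.
\begin{enumerate}
\item[(S1)] Let $n$ be large. If all words of length $\lambda_1n$ in a sequence of period $N$ are allowed, then each word $\bw$ with $|\bw|\le n$ occurs exactly $Nm([\bw])$ times per period.
\item[(S2)] For $n\in\cS$, some allowed word of length at most $C_1n$ contains all allowed words of length $3n$.
\item[(S3)] For every $\ve>0$ and all large $n\in\cS$, we have $\|DT^t|E^s_x\|\ge e^{-\chi t-\ve n}$ for all $x\in X$ and $0\le t\le2n$.
\end{enumerate}
\end{theorem}

The proof is given at the end of the section.

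\subsection{Zero entropy and zero dimension}

\begin{lemma}\label{lem:entropy}
The measure $\mu$ has zero entropy.
\end{lemma}

\begin{proof}
Fix $A>1$. For small $\delta$ put $\ell=A\log(1/\delta)$ and $\rho=\delta^{a/(d+3)}$. For $x\in K$, let $V(x)$ be the set of $y\in K$ with $\dist(x,y)\le\delta$ and $\dist(\Phi^\ell x,\Phi^\ell y)\le\delta$. For Lipschitz $\psi$, set
\[
\Delta_\psi(x)=\max_{y\in V(x)}\int_0^\ell\bigl(\psi(\Phi^ty)-\psi(\Phi^tx)\bigr)\dd t\ge0.
\]
Cut an orbit into blocks of duration $\ell$ and replace each block by a maximizing one. This gives a $(2\delta,1)$-pseudo-orbit. Property~\textbf A and Birkhoff's theorem yield $\int\Delta_\psi\dd\mu\le C\ell\delta^a\|\psi\|_{\Lip}$.

Call $x$ \emph{good} if, for every $y\in V(x)$, the segment $\Phi^{[0,\ell]}y$ lies within $3\rho$ of the set $\Phi^{[0,\ell]}x$. Take a $\rho$-dense subset of $K$ with at most $C\rho^{-d}$ points $z$, and let $\psi_z=(2\rho-\dist(\cdot,z))_+$. If $x$ is not good, then $\Delta_{\psi_z}(x)\ge c\rho^2$ for some $z$. So the points that are not good have measure at most $C\ell\delta^a\rho^{-d-2}$, which tends to $0$.

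Let $x$ be good and fix $\ve>0$. Cut $[0,\ell]$ into at most $CA$ intervals, on each of which the flow expands distances by at most $\rho^{-1/2}$. For $y\in V(x)$ and the left end $s$ of each interval, record up to $\ve$ a time $t\in[0,\ell]$ with $\dist(\Phi^sy,\Phi^tx)\le3\rho$. Two points with the same records stay within $6\rho^{1/2}+C\ve$ of each other during $[0,\ell]$. There are at most $(2\ell/\ve)^{CA}=e^{o(\ell)}$ possible records.

The good points are covered by $C\delta^{-2d}=Ce^{2d\ell/A}$ sets $V(x)$ with $x$ good. Hence they are covered by $e^{2d\ell/A+o(\ell)}$ Bowen balls of length $\ell$ and radius $C\ve$. Katok's entropy formula \cite{Ka80}, applied to an ergodic time map of the flow, bounds the entropy by $2d/A$. Let $A\to\infty$.
\end{proof}

\begin{lemma}\label{lem:section}
There are sections with arbitrarily short return times, and every section has box dimension zero.
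\end{lemma}

\begin{proof}
We use a result of Ledrappier and Young \cite[Theorems C and F]{LY85}: the upper pointwise dimension of an ergodic measure of zero entropy for a $C^2$ diffeomorphism is at most the multiplicity of the exponent $0$. We apply it to an ergodic time map on the energy level, which is regular near $K$. (A neighborhood of $K$ can be embedded in a closed manifold, with the vector field cut off.) Thus there is $x\in K$ with $\mu(B(x,\delta))\ge\delta^{1+o(1)}$ as $\delta\to0$.

The tube swept out by $B(x,\delta)$ in a short fixed time has measure $\delta^{o(1)}$. By the pigeonhole principle, some orbit segment $O_\delta\subset K$, of duration between $1$ and $\delta^{-o(1)}$, starts and ends in $B(x,\delta)$. Repeating it gives a $(2\delta,1)$-pseudo-orbit.

Suppose that a point $z$ of one of the segments $O_\delta$, $O_{\delta^2}$ is at distance $\rho$ from the other. The function $(\rho-\dist(\cdot,z))_+$ has average at least $\rho^2\delta^{o(1)}$ on the first and vanishes on the second. Property~\textbf A gives $\rho\le\delta^{a/3}$ for small $\delta$. Hence all segments $O_{\delta^{2^i}}$ lie within $2\delta^{a/3}$ of $O_\delta$. Their empirical measures converge to $\mu$, so $K$ also lies within $2\delta^{a/3}$ of $O_\delta$. It follows that $\pi(K)$ meets any compact transversal disc in a set of box dimension zero.

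Such a set is totally disconnected. So a nonempty compact, relatively open piece of it, in the interior of a disc in a rational hyperplane, defines a section. To shorten the return times, cut this section into small clopen sets. Then cross the bundle of return arcs of each set by further rational hyperplanes, at short time steps.
\end{proof}

\subsection{Exact frequencies}
Fix a section $X$. Write $x\sim_jy$ if $x$ and $y$ can be joined by a finite sequence in $X$ with steps at most $e^{-j}$. Let $\cP_j$ be the partition into equivalence classes, called \emph{cells}. By Lemma~\ref{lem:section} there are $e^{o(j)}$ cells, and for large $j$ their diameters are at most $e^{-j/2}$. A \emph{$j$-cycle} of length $N$ is a sequence $(x_i)_{i\in\Z/N\Z}$ in $X$ with $Tx_i\sim_jx_{i+1}$.

\begin{lemma}\label{lem:exact}
There is an integer $\lambda\ge3$ such that, for large $j$, every $\lambda j$-cycle of length $N$ visits each $P\in\cP_j$ exactly $Nm(P)$ times.
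\end{lemma}

\begin{proof}
The function $1_P$ is $e^j$-Lipschitz. Multiply it by a bump in the flow direction and apply Property~\textbf A, and do the same with $1_X$. If $\lambda$ is large, this shows that the frequency of $P$ along any $\lambda j$-cycle is within $e^{-j}$ of $m(P)$.

A $\lambda j$-cycle splits into $\lambda j$-cycles of length at most $|\cP_{\lambda j}|=e^{o(j)}$. Two fractions with denominators $e^{o(j)}$ that differ by at most $2e^{-j}$ are equal. So all $\lambda j$-cycles give $P$ the same frequency. Long returning orbit segments show that it is $m(P)$.
\end{proof}

In particular, the numbers $m(P)$, $P\in\cP_j$, are rational. Let $Q(j)$ be their least common denominator. For large $j$,
\begin{equation}\label{eq:Q}
m(P)\ge1/Q(j),\qquad|\cP_j|\le Q(j),\qquad Q(j)\text{ divides the length of every $\lambda j$-cycle}.
\end{equation}
The function $Q$ is nondecreasing and unbounded, since $X$ is infinite. Also $Q(j)\le|\cP_{\lambda j}|=e^{o(j)}$. Put $\Lambda=\lambda^3$.

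\begin{lemma}\label{lem:ends}
Let $j$ be large and $n\le Q(j)$. If $x\sim_{\Lambda j}y$ and $T^nx\sim_{\Lambda j}T^ny$, then $T^ix\sim_jT^iy$ for $0\le i\le n$.
\end{lemma}

\begin{proof}
Choose $N>n$ with $T^Nx\sim_{\Lambda j}x$. The first $N$ iterates of $x$ form a $\Lambda j$-cycle. So does the sequence in which the first $n$ of them are replaced by the iterates of $y$. By Lemma~\ref{lem:exact}, there is a permutation $\sigma$ of $\{0,\dots,n-1\}$ with $T^iy\sim_{\lambda^2j}T^{\sigma(i)}x$.

Suppose that $i<n$ and $T^iy\sim_{\lambda j}T^ix$, as is true for $i=0$. Then $T^ix\sim_{\lambda j}T^{\sigma(i)}x$. Since $|\sigma(i)-i|<Q(j)$, \eqref{eq:Q} forces $\sigma(i)=i$. Thus $T^iy\sim_{\lambda^2j}T^ix$. As $T$ is Lipschitz, $T^{i+1}y\sim_{\lambda j}T^{i+1}x$, and we conclude by induction.
\end{proof}

\subsection{Linear recurrence}

\begin{prop}\label{prop:linear}
We have $\liminf_{j\to\infty}Q(j)/j<\infty$.
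\end{prop}

\begin{proof}
Pesin charts \cite{KM95} provide $\chi'>0$ with the following property. For each $\ve>0$ there are $c>0$ and $Y\subset X$ with $m(Y)>0.99$ such that, if $x\in Y$ and $\dist(T^tx,T^ty)\le ce^{-\ve|t|}$ for $|t|\le N$, then $\dist(x,y)\le e^{-\chi'N}/c$. Take $A=\lceil3\Lambda/\chi'\rceil$ and $\ve=1/(4A)$. For large $i$ we obtain
\begin{equation}\label{eq:pesin}
x\in Y\text{ and }T^tx\sim_iT^ty\text{ for }|t|\le Ai\quad\Longrightarrow\quad x\sim_{2\Lambda i}y.
\end{equation}

Let $j$ be large. Given $P,P'\in\cP_{\Lambda j}$, the set $P\cap T^{-n}P'$ is nonempty for at most one $n\in[0,Q(j))$. Indeed, two such orbit segments can be closed to $\Lambda j$-cycles by the same segment from $P'$ to $P$, so their lengths agree modulo $Q(j)$. Hence for some $n\in[Q(j)/2,Q(j))$, at most $3Q(\Lambda j)^2/Q(j)$ of these sets are nonempty.

By Markov's inequality, the points $x$ with $T^tx\notin Y$ for at most $n/10$ times $t\in[0,n]$ have measure at least $1/2$. So one such $x$ lies in a set $V=P\cap T^{-n}P'$ with
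\[
m(V)\ge\frac{Q(j)}{6Q(\Lambda j)^2}.
\]

We construct nested intervals $I_s$ such that $T^tx\sim_{2^sj}T^ty$ for all $y\in V$ and $t\in I_s$. By Lemma~\ref{lem:ends} we can take $I_0=[0,n]$. Suppose that $I_s$ is given and $A2^sj\le n/10$. Move each end of $I_s$ inward by $A2^sj$, and then further to the first time $t$ with $T^tx\in Y$. This defines $I_{s+1}$. Each end has moved by at most $n/5+n/10$ in total. At the ends of $I_{s+1}$ we have $T^tx\sim_{\Lambda2^{s+1}j}T^ty$, by \eqref{eq:pesin}. Lemma~\ref{lem:ends}, with $2^{s+1}j$ in place of $j$, gives the required property of $I_{s+1}$.

The construction stops at a level $i=2^sj>n/(10A)$, and $T^{\lfloor n/2\rfloor}V$ lies in one cell of $\cP_i$. Some point of that cell returns to it within time $1/m(V)$, which gives an $i$-cycle. By \eqref{eq:Q}, with $c=1/(20A\lambda)$,
\begin{equation}\label{eq:recursion}
Q\bigl(\lfloor cQ(j)\rfloor\bigr)\le6\,Q(\Lambda j)^2/Q(j)\qquad\text{for all large }j.
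\end{equation}
If $Q(\Lambda j)/Q(j)$ is bounded along a subsequence, then \eqref{eq:recursion} proves the proposition. Otherwise, for every $s$ we have $Q(j)\ge j^s$ for large $j$. Then \eqref{eq:recursion} gives $Q(\Lambda j)\ge Q(j)^{2\Lambda}$ for large $j$. Iterating this inequality contradicts $\log Q(j)=o(j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Fix $C_0$ such that $Q(j)\le C_0j$ for infinitely many $j$, and call these $j$ \emph{good}. Let $\ve$ be small, let $j$ be large and good, and let $m(Y)>1-\ve/C_0$. We claim that
\begin{equation}\label{eq:near}
\text{for every }x\in X\text{ there is }t\in[0,\ve j]\text{ with }\dist(T^tx,Y)\le e^{-j/(3\lambda)}.
\end{equation}
Let $P\in\cP_j$ contain $x$. The sets $T^tP$, $0\le t\le\ve j$, have diameters at most $e^{-j/3}$. If they are disjoint, their union has measure at least $\ve/C_0$ and meets $Y$. If not, they contain a $j$-cycle. By Lemma~\ref{lem:exact}, this cycle visits every cell of $\cP_{\lfloor j/\lambda\rfloor}$, and one of these meets $Y$. This proves \eqref{eq:near}.

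Take $c_1>0$ small, independent of $\ve$, and put $N=\lfloor c_1j\rfloor$. At two points within $e^{-j/(3\lambda)}$ of each other, the matrices $DT^{\pm N}$ differ by at most $1$. By the theorems of Oseledets and Egorov, we can choose $Y$, independently of $j$, so that
\[
\max\bigl(|DT^Nv|,|DT^{-N}v|\bigr)\ge e^{\chi N/2}|v|
\]
for all large $N$ and all vectors $v$ over $Y$. By \eqref{eq:near}, every vector $v$ over $X$ then satisfies $\sup_t|DT^tv|\ge e^{\chi N/2-C\ve j}|v|/2$. With $\ve$ small and $j\to\infty$, we see that no nonzero vector has a bounded orbit. A cocycle over a minimal base with this property is uniformly hyperbolic \cite{SS74}.

Thus $T|_X$ is expansive, and a fine clopen partition identifies it with a subshift. Points whose sequences agree on $[-n,n]$ are within $Ce^{-cn}$, and points within $e^{-Cn}$ have sequences that agree on $[-n,n]$. So a periodic sequence as in (S1) defines a $\lambda j$-cycle with $j=\lceil Cn\rceil$, if $\lambda_1$ is large enough. Lemma~\ref{lem:exact} gives (S1).

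Let $\cS$ consist of the numbers $n=\lfloor c_2j\rfloor$ with $j$ large and good, where $c_2$ is small. Some orbit segment of length at most $|\cP_j|\le C_0j$ is a $j$-cycle. It visits every cell of $\cP_{\lfloor j/\lambda\rfloor}$, and each such cell determines a word of length $3n$. This gives (S2).

Finally, choose $Y$ so that $\|DT^t|E^s_y\|\ge c_\ve e^{-(\chi+\ve)t}$ for $y\in Y$ and $t\ge0$. The bundle $E^s$ is H\"older. So if $c_2$ is small, independently of $\ve$, this bound holds for $t\le2n$, up to a factor $2$, at all points within $e^{-j/(3\lambda)}$ of $Y$. By \eqref{eq:near} it holds on all of $X$ up to a factor $e^{C\ve j}$. Since $\ve$ is arbitrary, (S3) follows.
\end{proof}

\section{Polygons}\label{sec:poly}

We first note that, with $c_0=1/(3\lambda_1)$,
\begin{equation}\label{eq:period}
\text{an allowed word of large length $\ell$ has no period $N\le c_0\ell$}.
\end{equation}
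Indeed, by (S1) its periodic extension would contain all allowed words of length $n=\lfloor\ell/(2\lambda_1)\rfloor$. An infinite subshift has more than $n$ such words, so $N>n$. In particular, two occurrences of the word are always more than $c_0\ell$ apart.

\begin{definition}
A \emph{polygon} with \emph{core} $\bw$ and \emph{arm length} $h$ is an integer-valued function $D$ on the pairs $(\bu,\bv)$ of words of length $h$ such that
\[
\sum_{\bu}D(\bu,\bv)=0\ \text{ for all }\bv,\qquad\sum_{\bv}D(\bu,\bv)=0\ \text{ for all }\bu.
\]
Its \emph{words} are the $\bu\bw\bv$ with $D(\bu,\bv)\ne0$. It is \emph{$s$-essential} if there are words $\bu_0,\bv_0$ of length $s$ such that the sum $D_0$ of $D(\bu,\bv)$, over all $\bu$ ending with $\bu_0$ and all $\bv$ starting with $\bv_0$, is nonzero.
\end{definition}

\begin{prop}\label{prop:polygon}
There is an integer $B\ge2$ such that for every small $\kappa>0$ there is $\eta\in(0,\kappa]$ with the following property. For infinitely many $n\in\cS$ there exist:
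\begin{enumerate}
\item[(i)] a $\lfloor\kappa\eta n\rfloor$-essential polygon with arm length $\lfloor\eta n\rfloor$ and core length in $[n/B,2n]$, which has at most $B$ words, all allowed, and satisfies $|D|\le n^3$;
\item[(ii)] a sequence $\bo$ of period at most $Bn$, all of whose words of length $n$ are allowed.
\end{enumerate}
\end{prop}

\begin{proof}
Let $n\in\cS$ be large, and let $\bx$ be the word given by (S2). In this proof, \emph{bounded} means bounded independently of $n$ and $\kappa$.

\smallskip\noindent\emph{Step 1: there are few bispecial words.} An allowed word is \emph{bispecial} if it has at least two allowed extensions by a letter on each side. If its length lies in $[n/(2\lambda_1),2n]$, it then has two occurrences in $\bx$ that differ both in the preceding and in the following letter. Cut $\bx$ into blocks of length $\lfloor n/(5\lambda_1)\rfloor$. The first occurrence contains one of the blocks. The word is determined by this block and the shift between the two occurrences, because it is the maximal common extension. By \eqref{eq:period}, the number of such pairs is bounded. So there are at most $B_0$ bispecial words in this range of lengths, with $B_0$ bounded. Choose $\bar n\in[n,2n]$ such that none has length in $[\bar n-n/(B_0+2),\bar n]$.

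\smallskip\noindent\emph{Step 2: two cycles.} Consider the Rauzy graph whose edges are the allowed words of length $\bar n$. It is strongly connected, it is not a single cycle, and it has at most $C_1n$ edges. Take two distinct simple cycles. They give periodic sequences $\bo,\bo'$ with periods $N,N'\le C_1n$, and $\bo$ satisfies (ii). For a word $\bz$ with $|\bz|\le\bar n$, put
\[
D(\bz)=N'\,\#_{\bo}(\bz)-N\,\#_{\bo'}(\bz),
\]
where $\#$ counts occurrences per period. For $|\bz|<\bar n$, the number $D(\bz)$ is the sum of the values of $D$ on the one-letter extensions of $\bz$, on either side. The function $D$ vanishes on words that are not allowed. By (S1), it also vanishes on words of length at most $\bar n/\lambda_1$. It does not vanish on all words of length $\bar n$.

Call $\bz$ \emph{minimal} if $D(\bz)\ne0$ and $D$ vanishes on its proper subwords. Deleting the first and last letters of a minimal word leaves a bispecial word. So the number of minimal words is bounded, and their lengths lie in $[n/\lambda_1,\,\bar n-n/(B_0+2)+2]$.

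\smallskip\noindent\emph{Step 3: isolating one minimal word.} Let $\bz_0$ be a shortest minimal word. For each occurrence of the middle third of $\bz_0$ in a minimal word $\bz$, align $\bz$ with $\bz_0$ along it, and record the distance between their left ends. By \eqref{eq:period}, a bounded number $B_1$ of distances is recorded. Hence for some $\eta\in\{\kappa,\kappa^3,\dots,\kappa^{2B_1+1}\}$, none lies in $[s,h]$, where $s=\lfloor\kappa\eta n\rfloor$ and $h=\lfloor\eta n\rfloor$. The same $\eta$ works for infinitely many $n$.

Write $\bz_0=\bu_0\bw\bv_0$ with $|\bu_0|=|\bv_0|=s$. For small $\kappa$ we have $h<|\bz_0|/4$ and $|\bw|+2h\le\bar n$. Suppose that $D(\bu\bw)\ne0$ for some $\bu$ of length $h$. Then $\bu\bw$ contains a minimal word $\bz$, and $|\bz|\ge|\bz_0|$. So $\bz$ starts between $s$ and $h$ places to the left of the start of $\bz_0$, and covers its middle third. This is impossible. In the same way, $D(\bw\bv)=0$ for all $\bv$ of length $h$.

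Therefore $D(\bu,\bv)=D(\bu\bw\bv)$ is a polygon. It is $s$-essential because $D_0=D(\bz_0)\ne0$, and $|D|\le NN'\le n^3$. Its words give distinct occurrences of $\bw$ in $\bx$, so their number is bounded by \eqref{eq:period}.
\end{proof}

\section{Models and actions of polygons}\label{sec:model}

We now describe a countable collection of coincidences, defined without reference to the random potential. We do not assume \eqref{eq:standing} in this section or the next.

\subsection{Models}

\begin{definition}\label{def:model}
A \emph{model of precision $\ve$} consists of the following data.
\begin{itemize}
\item A finite directed graph. Its paths, written as words in the vertices, are called \emph{admissible}. There are at most $Ce^{\ve n}$ admissible words of length $n$.
\item For each vertex, a rational hyperplane with a rational origin, identified with $\R^{d-1}$.
\item Numbers $0<\rho'<\rho$ and $\theta\in(0,1)$, and an open ball $U\subset C^6(M)$.
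\item For each edge $\mathsf{ab}$, a family of zero energy arcs of $L-g$, joining $q$ in the hyperplane of $\mathsf a$ to $q'$ in that of $\mathsf b$, for $|q|,|q'|<\rho$ and $g\in U$. Their durations are bounded below, and their action $S_{\mathsf{ab}}(q,q';g)=\int(L-g)\dd t$ is $C^5$ with bounded derivatives.
\end{itemize}
An admissible word $\omega_0\cdots\omega_N$, potentials $g_i\in U$, and end points $|q_0|,|q_N|<\rho'$ define a \emph{discrete action}
\[
W(q_1,\dots,q_{N-1})=\sum_{i=0}^{N-1}S_{\omega_i\omega_{i+1}}(q_i,q_{i+1};g_i),\qquad|q_i|<\rho.
\]
A closed admissible word defines a \emph{periodic} discrete action, with no end points. We require, for some $C$:
\begin{enumerate}
\item[(M1)] Every periodic discrete action, and every convex combination of discrete actions of the same length, has Hessian at least $1/C$ everywhere, and has a critical point.
\item[(M2)] If the words in such a combination coincide on an interval $I$ of sites, then the inverse $G$ of the Hessian satisfies $\|G(i,j)\|\le C\theta^{|[i,j]\cap I|}$ for $i\le j$.
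\end{enumerate}
\end{definition}

We take $\ve,\rho,\rho',\theta$ rational, and take the center and radius of $U$ from fixed countable dense sets. We also require each family of arcs to be singled out by a rational box of initial velocities and durations. So \emph{there are countably many models}.

The critical point in (M1) is unique, and we write $E$ for the critical value. Since the arcs have zero energy, they are critical for the action with free time. Therefore
\begin{equation}\label{eq:variation}
\partial_gS_{\mathsf{ab}}\cdot\psi=-\int\psi\dd t\qquad\text{along the arc}.
\end{equation}

We let $W$ depend on parameters of two kinds. A parameter $t$ of the first kind adds $t\psi$ to some of the $g_i$, where $\|\psi\|_{C^6}$ is bounded. A parameter $t\in[0,1]$ of the second kind interpolates affinely between two choices of an initial part of the word and of $q_0$, or between two choices of a final part and of $q_N$. A difference between the two choices is then an integral of a $t$-derivative.

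\begin{lemma}\label{lem:tree}
Every derivative of $E$ of order between $1$ and $5$ in these parameters is at most $CN^C$, also in the periodic case. Suppose that the words coincide on $I$. If one of the differentiated parameters affects only terms to the left of site $i$, and another only terms to the right of site $j\ge i$, then the derivative is at most $CN^C\theta^{|[i,j]\cap I|}$.
\end{lemma}

\begin{proof}
At the critical point $q$ we have $\partial_tE=\partial_tW$ and $\partial_tq=-G\,\partial_t\nabla W$. The total derivative of $G$ is $-GH'G$, where $H'$ is the total derivative of the Hessian. By induction, a derivative of $E$ of order at most $5$ is a sum of at most $CN^C$ products, each described by a tree of bounded size. A vertex carries a partial derivative, of order at most $5$, of one term of $W$. An edge carries a block of $G$ joining sites of two such terms. Each parameter is attached to a vertex whose term it affects. All factors are bounded. The edges of the path between the two distinguished parameters cover $[i,j]$, up to a bounded number of sites. Now use (M2).
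\end{proof}

\subsection{The action of a polygon}
Fix a model and an integer $B\ge2$. An \emph{$n$-datum} consists of a polygon and a closed admissible word $\bo$ of length at most $Bn$. The polygon has core length $\ell\le2n$ and arm length $h\le n$. It has at most $B$ words, all admissible, and $|D|\le n^3$. For large $n$ there are at most $e^{5B\ve n}$ such data. We write $x\lesssim y$ if $|x|\le Cn^Cy$, with $C$ independent of $n$ and of the datum.

Let $E(\bu\bw\bv;y,z;g)$ be the critical value with end points $y,z$ and with all $g_i$ equal to $g$. The \emph{action of the polygon} is
\[
F(g)=\sum_{\bu,\bv}D(\bu,\bv)\,E(\bu\bw\bv;0,0;g).
\]
Below, derivatives with respect to $g$ are measured in the $C^6$ norm.

\begin{lemma}\label{lem:F}
The function $F$ and its first three derivatives are $\lesssim\theta^\ell$. Replace the end points $0,0$ by points $y_{\bu},z_{\bv}$ that depend only on $\bu$ and only on $\bv$, respectively. Then $F$ and its first two derivatives change by $\lesssim\theta^{\ell+h}$.
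\end{lemma}

\begin{proof}
Fix one word $\bu_*\bw\bv_*$ of the polygon. The row and column sums of $D$ vanish. So we may replace $E(\bu\bw\bv)$ by
\[
E(\bu\bw\bv)-E(\bu_*\bw\bv)-E(\bu\bw\bv_*)+E(\bu_*\bw\bv_*).
\]
This is a double integral of a mixed derivative in two parameters separated by $\bw$, and Lemma~\ref{lem:tree} applies. For fixed $\bu$, the change caused by $y_{\bu}$ is similarly a combination of mixed differences in the initial point and in $(\bv,z_{\bv})$. These are separated by $\bu\bw$. The change caused by $z_{\bv}$ is symmetric.
\end{proof}

The Aubry set has zero energy for the potential $f-\beta(f)$, but $\beta$ is not smooth. We use $\bo$ to build a smooth substitute. Let $E_{\bo}(g)$ be the critical value of the periodic action of $\bo$. Define $\gamma(f)\in\R$ and $\hF(f)$ by
\[
f-\gamma(f)\in U,\qquad E_{\bo}(f-\gamma(f))=0,\qquad\hF(f)=F(f-\gamma(f)),
\]
whenever this is possible. By \eqref{eq:variation}, $E_{\bo}(f-\gamma)$ increases in $\gamma$ at a rate bounded below. So $\gamma(f)$ is unique, and it is $1$-Lipschitz in the supremum norm. Let $U'$ be the ball concentric with $U$ and of half its radius. If $f-\gamma(f)\in U'$, then $\gamma$ is defined on a ball of fixed radius about $f$. By Lemmas~\ref{lem:tree} and~\ref{lem:F},
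\begin{equation}\label{eq:Fhat}
\|D^i\hF\|\lesssim\theta^\ell\qquad(0\le i\le3).
\end{equation}

\subsection{Excluding polygons}
Let $p$ be as in \eqref{eq:expand}, and let $\zeta>0$. An $n$-datum is \emph{$\zeta$-degenerate} at $f$ if $f-\gamma(f)\in U'$ and
\begin{equation}\label{eq:degenerate}
|\hF(f)|\le\theta^\ell e^{-30\zeta n},\qquad|D^2\hF(f)(\varphi,\varphi')|\ge\theta^\ell
\end{equation}
for some $\varphi,\varphi'$ with $C^p$ norms at most $e^{\zeta n}$.

\begin{definition}
A potential $f$ has \emph{Property~\textbf B} if the following holds for every model, every $B$, and every rational $\zeta\ge B\ve$, where $\ve$ is the precision of the model. For all large $n$, no $n$-datum is $\zeta$-degenerate at $f$.
\end{definition}

\begin{theorem}\label{thm:prop}
\begin{enumerate}
\item[(i)] Property~\textbf B holds almost surely.
\item[(ii)] A potential that satisfies \eqref{eq:standing} does not have Property~\textbf B.
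\end{enumerate}
\end{theorem}

These two statements are verified in Sections~\ref{sec:i} and~\ref{sec:ii}.

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:prop}]
Let $\cB\subset C^6(M)$ be the set where the conclusion of the theorem fails. Suppose that $f$ has Properties~\textbf A and~\textbf B and that $\mu$ is hyperbolic. By Theorem~\ref{thm:prop}(ii), $\mu$ is carried by a periodic orbit or an equilibrium. By Lemma~\ref{lem:lock}, $f$ has the locking property. So Proposition~\ref{prop:A} and Theorem~\ref{thm:prop}(i) give
\begin{equation}\label{eq:null}
\nu_k(\cB-f_0)=0\qquad(f_0\in C^6(M),\ 6\le k<\infty).
\end{equation}

We check that $\cB$ is an $F_\sigma$ set. The pairs $(f,\mu)$, with $\mu$ a Mather measure of $f$, form a closed set whose projection to $f$ is proper. Hence non-uniqueness is an $F_\sigma$ condition. Let $\Sigma_i(f,\mu)$ be the integrated sum of the $i$ largest exponents. It is upper semicontinuous, so $\Sigma_i>\Sigma_{i-1}$ is an $F_\sigma$ condition. A unique Mather measure is hyperbolic exactly when $\Sigma_d>\Sigma_{d-1}$, or when $\Sigma_{d-1}>\Sigma_{d-2}$ and no equilibrium carries a Mather measure. The last condition is open in $f$, and failure of locking is closed. So $\cB$ is $F_\sigma$, and \eqref{eq:null} proves the theorem for finite $k$.

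For $k=\infty$ we convolve measures, as in \cite[Section~5]{HKL26}. Write $\cB$ as an increasing union of closed sets $\cB_k$, $k\ge7$. Let $\mathcal K_k$ be the closure in $C^6$ of the $C^7$ ball of radius $k$, which is compact. By \eqref{eq:null} and the portmanteau theorem, a sufficiently long finite truncation $g_k$ of the random series defining $\nu_k$ satisfies
\[
\mathbb P(f_0+g_k\in\cB_k)\le1/k\qquad\text{for all }f_0\in\mathcal K_k.
\]
Take the $g_k$ independent. Since $\|g_k\|_{C^k}\le2^{-k}$, the law of $g=\sum_kg_k$ has compact support in $C^\infty(M)$. For $f_0\in C^\infty(M)$ and large $k$, we always have $f_0+g-g_k\in\mathcal K_k$. So $\mathbb P(f_0+g\in\cB_k)\le1/k$, and hence $\mathbb P(f_0+g\in\cB)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The same argument shows that the exceptional pairs $(f,c)$ form a Borel set. The measure $\nu_k$ does not depend on the Lagrangian, so the first statement follows from \eqref{eq:null} and Fubini's theorem. In negative curvature, the flow of $\frac12|v|^2-f$ is Anosov on all high energy levels, because after rescaling it is $C^1$-close to the geodesic flow. The energy of the Mather measures tends to infinity with $\|c\|$. So alternative (ii) does not occur for large $\|c\|$.
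\end{proof}

\section{Verification of Theorem~\ref{thm:prop}~(i)}\label{sec:i}

By countability, we may fix the model, $B$, and $\zeta$. Let $n$ be large, and suppose that an $n$-datum is $\zeta$-degenerate at $f$. By \eqref{eq:expand} there are indices $i,i'$ with
\[
|D^2\hF(f)(e_i,e_{i'})|\ge c\,(ii')^4\theta^\ell e^{-2\zeta n}.
\]
By \eqref{eq:Fhat}, $i,i'\le e^{\zeta n}$. By polarization, one of the directions $e\in\{e_i,e_{i'},e_i+e_{i'}\}$ satisfies
\begin{equation}\label{eq:line}
f-\gamma(f)\in U',\qquad\theta^{-\ell}|\hF(f)|\le e^{-30\zeta n},\qquad\theta^{-\ell}|D^2\hF(f)(e,e)|\ge e^{-3\zeta n}.
\end{equation}

Fix the datum and the direction $e$. A line in this direction meets the cube of parameters in an interval of length at most $2$. Cut it into intervals of length about $e^{-4\zeta n}$. Suppose that one of them contains a point satisfying \eqref{eq:line}. By \eqref{eq:Fhat}, the second derivative of $\theta^{-\ell}\hF$ has modulus at least $e^{-3\zeta n}/2$ throughout that interval. So the part of it where $\theta^{-\ell}|\hF|\le e^{-30\zeta n}$ has length at most $Ce^{-27\zeta n/2}$. By Fubini's theorem, \eqref{eq:line} has probability at most $Ce^{-19\zeta n/2}$.

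There are at most $e^{5\zeta n}$ data and $3e^{2\zeta n}$ directions. So the probability that some $n$-datum is $\zeta$-degenerate is at most $Ce^{-5\zeta n/2}$. The Borel--Cantelli lemma finishes the proof. \qed

\section{Verification of Theorem~\ref{thm:prop}~(ii)}\label{sec:ii}

Assume \eqref{eq:standing}, and put $g_f=f-\beta(f)$. Fix a section $X$ with short return times, and a coding as in Theorem~\ref{thm:red}. We show that the polygons of Proposition~\ref{prop:polygon} are degenerate in a suitable model.

\subsection{Construction of the model}
The velocities in $K$ do not vanish, so the zero energy level of $L-g_f$ is fiberwise strictly convex near $K$. Since the return times are short, the return arcs extend to unique families of zero energy arcs, for nearby end points on the hyperplanes and for $g$ near $g_f$. Their actions $S(q,q';g)$ are $C^5$ with locally bounded derivatives. For $g=g_f$ they are generating functions of $T$, with invertible mixed derivative.

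For $x\in X$, let $H_x$ be the Hessian of $\sum_{i\in\Z}S(q_i,q_{i+1};g_f)$ at $q_i=\pi T^ix$. By (F2), $H_x\ge0$. Uniform hyperbolicity implies that $H_x$ has a uniformly bounded inverse $G_x$ on $\ell^2$ \cite{AMB92}. So $H_x\ge c$.

The projection $E^s_x\to\R^{d-1}$ is injective. Indeed, a vector in its kernel gives a decaying Jacobi field on $[0,\infty)$ that vanishes at $0$, and such a field has zero second variation. By compactness, this projection is an isomorphism with bounded inverse. The sequence $(G_x(t,0)\xi)_{t\ge0}$ is the decaying Jacobi field with initial value $G_x(0,0)\xi$, and $G_x(0,0)$ is uniformly positive definite. Hence, with uniform constants,
\begin{equation}\label{eq:green}
\|G_x(t,0)\|\asymp\|DT^t|E^s_x\|\qquad(t\ge0).
\end{equation}

\begin{lemma}\label{lem:model}
For every small rational $\ve>0$ there is a model of precision $\ve$ with $g_f\in U'$ and $\theta\le e^{-\chi+\ve}$, whose graph is that of a higher block presentation of $X$. For $g=g_f$, every orbit segment of $X$ is the critical point of the discrete action with its own word and end points.
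\end{lemma}

\begin{proof}
Let the vertices be the cylinders of radius $R_1$ in $X$, with the obvious edges. Choose each origin very close to the projection of its cylinder. By (S2), $X$ has zero entropy, so the bound on the number of admissible words holds for large $R_1$. Fix any $R_2$. If $\rho$ and $U$ are small and $R_1$ is large, then on any $R_2$ consecutive sites the Hessian of a discrete action is as close as we like to a block of some $H_x$.

Average over the $R_2$ ways of cutting the sites into blocks of length $R_2$. This writes the Hessian as an average of block diagonal matrices, up to an error $C/R_2$. So for large $R_2$ it is at least $c/2$. The same follows for periodic actions, by passing to long covers, and for convex combinations.

A block tridiagonal matrix with these bounds has an exponentially decaying inverse, by the Neumann series. So its inverse is bounded on $\ell^\infty$. Given $\rho$, take $\rho'$ and $U$ so small, and then $R_1$ so large, that $\|\nabla W(0)\|_\infty\ll\rho$ and the cylinders project within $\rho'$ of their origins. The path defined by $\nabla W(q(t))=(1-t)\nabla W(0)$ then stays in the domain and ends at a critical point. This proves (M1), and the last assertion follows from uniqueness.

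For (M2), the lower bound on the Hessian gives a constant $C_*$, independent of $\ve$, with the following property. A solution of the linearized equation on an interval is bounded by $C_*$ times the larger of its boundary values. By unique ergodicity \cite{Fu97} and the symmetry of the exponents, the norms $\|DT^t|E^s\|$ and $\|DT^{-t}|E^u\|$ are uniformly $O(e^{-(\chi-\ve/2)t})$. Choose a rational $\theta\in(e^{-\chi+\ve/2},e^{-\chi+\ve}]$. Splitting a Jacobi field along $X$ into stable and unstable parts, we find $R$ such that
\begin{equation}\label{eq:window}
|\xi_t|\le C_*^{-1}\theta^R\max(|\xi_{t-R}|,|\xi_{t+R}|),
\end{equation}
with room to spare. Taking $R_2>2R$ above, we get \eqref{eq:window} for every solution of the linearized equation on a window $[t-R,t+R]\subset I$.

Let $\xi$ be a column of $G$ with index $j$, and put $\xi^*_t=\max_{i\le t}|\xi_i|$. It vanishes at the left end and solves the equation to the left of $j$. So $\xi^*_t\le C_*|\xi_t|$ for $t\le j$. By \eqref{eq:window}, $\xi^*_t\le\theta^R\xi^*_{t+R}$ whenever $[t-R,t+R]\subset I$ and $t+R\le j$. Iterating gives (M2).
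\end{proof}

\subsection{Choice of constants}
Let $B$ be given by Proposition~\ref{prop:polygon}. Fix an integer $C_2\ge4$ with $c_0(C_2-1)\ge1$. Below, a constant $C_3$ will appear that depends only on $f$, the section, its coding, and $p$.

Choose $\kappa$ small in terms of these data, with $\kappa\le\chi/(200C_3)$ in particular. Let $\eta$ be given by Proposition~\ref{prop:polygon}. Choose rational numbers
\[
\zeta\in[C_3\kappa\eta,\,2C_3\kappa\eta],\qquad0<\ve\le\min\{\chi\kappa\eta/10,\ \zeta/B\},
\]
and take the model of Lemma~\ref{lem:model}. Finally, let $n$ be large among the values given by Proposition~\ref{prop:polygon}, and put
\[
h=\lfloor\eta n\rfloor,\qquad s=\lfloor\kappa\eta n\rfloor,\qquad r=C_2s\le h.
\]
Rewrite the polygon and $\bo$ in the alphabet of the model. This shortens the core by $2R_1$ letters and affects nothing else that we use. We obtain an $n$-datum with $\ell\ge n/(2B)$. Number the sites so that $\bw$ occupies $0,\dots,\ell-1$.

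For each arm $\bu$, choose an orbit $x_{\bu}$ of $X$ that reads $\bu\bw$ on the corresponding sites. Let $y_{\bu}$ be its position at the first site of $\bu$. Define $x_{\bv}$ and $z_{\bv}$ symmetrically. Let $F_*$ be the action of the polygon with these end points.

\subsection{The action is small}

\begin{lemma}\label{lem:small}
We have $F_*(g_f)\lesssim\theta^{\ell+h}$.
\end{lemma}

\begin{proof}
With $u$ as in (F2), put
\[
\tE(\bm\omega;y,z)=E(\bm\omega;y,z;g_f)-u(z)+u(y).
\]
Then $\tE\ge0$, with equality for orbit segments of $X$. Since the row and column sums of $D$ vanish, we may replace $E$ by $\tE$ in $F_*(g_f)$. The terms containing $u$ also cancel in mixed differences.

Let $\bu\bw\bv$ be a word of the polygon. It is allowed, so $\tE(\bu\bw\bv;y,z)=0$ for some $y,z$. Also $\tE(\bu\bw\bv';y_{\bu},z')=0$ for the segment of $x_{\bu}$. Lemma~\ref{lem:tree}, applied across $\bu\bw$, gives
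\[
\tE(\bu\bw\bv;y_{\bu},z)+\tE(\bu\bw\bv';y,z')\lesssim\theta^{\ell+h}.
\]
Both terms are nonnegative, so each satisfies this bound. Symmetrically, $\tE(\bu\bw\bv;y,z_{\bv})\lesssim\theta^{\ell+h}$. One more mixed difference, in the two end points, gives $\tE(\bu\bw\bv;y_{\bu},z_{\bv})\lesssim\theta^{\ell+h}$.
\end{proof}

All words of length $n$ in $\bo$ are allowed. So $\bo$ is the itinerary of a periodic sequence in $X$ whose jumps are $O(e^{-cn})$, with $c$ independent of $\kappa$ and of the model. At this sequence, the periodic action for $g_f$ is $\lesssim e^{-cn}$ by (F2), and so is its gradient. Therefore $E_{\bo}(g_f)\lesssim e^{-cn}$, and
\begin{equation}\label{eq:gamma}
\gamma(f)-\beta(f)\lesssim e^{-cn},\qquad f-\gamma(f)\in U'.
\end{equation}
Moreover, the critical point of the periodic action for $f-\gamma(f)$ is within $\lesssim e^{-cn}$ of that sequence. Lemmas~\ref{lem:F} and~\ref{lem:small} now give $\hF(f)\lesssim\theta^\ell(\theta^h+e^{-cn})$. For small $\kappa$ and large $n$ it follows that
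\[
|\hF(f)|\le\theta^\ell e^{-\chi\eta n/2}\le\theta^\ell e^{-30\zeta n}.
\]
This is the first condition in \eqref{eq:degenerate}.

\subsection{The second derivative is large}
Let $\bu_0,\bv_0$ witness that the polygon is $s$-essential. Let $\bm c$ be $\bu_0$ followed by the first $r-s$ letters of $\bw$. Let $\bm c'$ be the last $r-s$ letters of $\bw$ followed by $\bv_0$. In $\bu_0\bw\bv_0$, the word $\bm c$ ends at site $i_0$ and the word $\bm c'$ starts at site $j_0$, where
\[
i_0=r-s-1,\qquad j_0=\ell-r+s.
\]
Put $\Delta=j_0-i_0$. Since $r\ge4s$, we have $\Delta+s\le\ell-r$.

\smallskip\noindent\emph{Step 1: the perturbations.} Let $Z\subset X$ be the cylinder of points that read $\bm c$ on the sites $-r+1,\dots,0$. It lies in one element $\mathsf a$ of the original coding partition. Use affine coordinates $(q,t)$ near $\pi(\mathsf a)$, in which the hyperplane is $\{t=0\}$ and $K$ crosses it toward $t>0$. Choose $q_*\in\pi(Z)$ and a unit vector $\xi$, and put
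\[
\psi(q,t)=b(t)\,\langle\xi,q-q_*\rangle
\]
times a fixed cutoff equal to $1$ near $\pi(\mathsf a)$. Here $b\ge0$ is smooth, has integral $1$, and is supported in $(0,\tau)$. For small $\tau$ and a suitable cutoff, the support of $\psi$ meets only the return arcs that start in $\mathsf a$.

By \eqref{eq:variation}, along an arc starting near $Z$ the gradient of $\partial_gS\cdot\psi$ in the two end points is
\begin{equation}\label{eq:J}
J=-\varpi\,(\xi,0)+O(\tau+|q-q_*|).
\end{equation}
Here $\varpi$ is the reciprocal of the normal velocity, and it is bounded above and below. We fix $\tau$ small, depending only on $f$ and the section.

Inside the support of $\psi$, the arcs from $Z$ and the arcs from $X\setminus Z$ are at least $e^{-Cr}$ apart, by (F1). Multiplying $\psi$ by a further cutoff, we obtain a smooth $\varphi$ with these properties. It equals $\psi$ within $e^{-Cr}$ of the return arcs from $Z$, it vanishes within $e^{-Cr}$ of the other return arcs, and $\|\varphi\|_\infty\le C$. Also
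\[
\|\varphi\|_{C^p}\le e^{C_3s}\le e^{\zeta n},
\]
which defines $C_3$. Construct $\psi'$, $J'$, and $\varphi'$ in the same way, from a unit vector $\xi'$ and the cylinder of points that read $\bm c'$ on the sites $0,\dots,r-1$.

\smallskip\noindent\emph{Step 2: localization.} Consider the critical point for $(\bu\bw\bv;y_{\bu},z_{\bv};g_f)$. By (M2), it is within $\lesssim\theta^{\ell/2}$ of the orbit $x_{\bu}$ at the sites $i\le\ell/2$, and of the orbit $x_{\bv}$ at the sites $i\ge\ell/2$. For small $\kappa$, this distance is much less than $e^{-Cr}$.

Extend $\bu\bw\bv$ to the left by the itinerary of $x_{\bu}$, and to the right by that of $x_{\bv}$. Let $\alpha_i=1$ if an occurrence of $\bm c$ ends at site $i$, and $\alpha_i=0$ otherwise. Let $\alpha'_j=1$ if an occurrence of $\bm c'$ starts at site $j$, and $\alpha'_j=0$ otherwise. Near the $i$-th arc we have $\varphi=\alpha_i\psi$ and $\varphi'=\alpha'_i\psi'$. Thus
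\begin{equation}\label{eq:sum}
D^2F_*(g_f)(\varphi,\varphi')=\sum_{i,j}\ \sum_{\bu,\bv}D(\bu,\bv)\,\alpha_i\alpha'_j\,E_{ij}(\bu,\bv),
\end{equation}
where $E_{ij}$ is the mixed derivative obtained by adding $\psi$ to $g_i$ and $\psi'$ to $g_j$. The functions $\psi,\psi'$ have bounded norms, so Lemma~\ref{lem:tree} applies to $E_{ij}$.

The product $\alpha_i\alpha'_j$ can depend on $\bu$ only if $i<r-1$ or $j<0$. In that case we call the pair $(i,j)$ \emph{left}. It can depend on $\bv$ only if $i\ge\ell$ or $j>\ell-r$. In that case we call the pair \emph{right}. We estimate the inner sum in \eqref{eq:sum} case by case.
\begin{itemize}
\item The pair is neither left nor right. The inner sum is a combination of mixed differences in $\bu$ and $\bv$, so it is $\lesssim\theta^\ell$.
\item The pair is left but not right. Sum first over $\bv$. This gives differences in $\bv$ of $E_{ij}$, where $\min(i,j)<r$. So the inner sum is $\lesssim\theta^{\ell-r}$. The opposite case is symmetric.
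\item We have $j<0$ and $i\ge\ell$. Then $E_{ij}\lesssim\theta^\ell$.
\item We have $i<r-1$ and $j>\ell-r$, and $(i,j)\ne(i_0,j_0)$. If $\alpha_i=1$ and $0<|i-i_0|\le s$, then the first $r-s$ letters of $\bw$ have period $|i-i_0|$, contrary to \eqref{eq:period}. So $\alpha_i=1$ forces $i=i_0$ or $i<i_0-s$. Likewise, $\alpha'_j=1$ forces $j=j_0$ or $j>j_0+s$. Hence $\alpha_i\alpha_j'E_{ij}\lesssim\theta^{\Delta+s}$.
\end{itemize}
So all pairs other than $(i_0,j_0)$ together contribute $\lesssim\theta^{\Delta+s}$. The first two cases also show that
\begin{equation}\label{eq:constants}
D^2F_*(g_f)(\varphi,1)\lesssim\theta^{\ell-r},\qquad D^2F_*(g_f)(1,\varphi')\lesssim\theta^{\ell-r}.
\end{equation}

\smallskip\noindent\emph{Step 3: the main term.} We have $\alpha_{i_0}\alpha'_{j_0}=1$ exactly when $\bu$ ends with $\bu_0$ and $\bv$ starts with $\bv_0$. Fix $x\in X$ that reads one such word of the polygon. By Lemma~\ref{lem:tree}, changing the arms and the end points changes $E_{i_0j_0}$ by $\lesssim\theta^{\ell-r}$.

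For the orbit segment of $x$ itself, $E_{i_0j_0}=-\langle J',GJ\rangle$. Here $J$ is placed at the sites $i_0,i_0+1$, and $J'$ at the sites $j_0,j_0+1$. On these entries $G$ differs from $G_x$ by $O(\theta^{\ell+h-r})=O(\theta^\ell)$. Indeed, by the resolvent identity the difference is a sum of products that pass through an end of the segment. So the pair $(i_0,j_0)$ contributes
\[
-D_0\,\langle J',G_xJ\rangle
\]
up to an error $\lesssim\theta^{\ell-r}$, where $D_0$ is a nonzero integer.

By \eqref{eq:green}, the four blocks of $G_x$ involved have comparable norms. Choose $\xi,\xi'$ with $\langle\xi',G_x(j_0,i_0)\xi\rangle=\|G_x(j_0,i_0)\|$. Since $\tau$ is small, \eqref{eq:J}, \eqref{eq:green}, and (S3) give
\[
|\langle J',G_xJ\rangle|\ge c\,e^{-\chi\Delta-\ve n}.
\]
On the other hand, by the choice of $\ve$,
\[
\theta^{\Delta+s}\le e^{-\chi\Delta-\chi s+2\ve n}\le Ce^{-\chi\Delta-8\ve n}.
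\]
Hence, for large $n$,
\begin{equation}\label{eq:large}
|D^2F_*(g_f)(\varphi,\varphi')|\ge e^{6\ve n}\theta^{\Delta+s}.
\end{equation}

\smallskip\noindent\emph{Step 4: passing to $\hF$.} Put $\dot\gamma=D\gamma(f)\varphi$ and $\dot\gamma'=D\gamma(f)\varphi'$. These numbers are bounded, because $\varphi$ and $\varphi'$ are bounded. Near each arc of the periodic critical point, $\varphi$ equals $\psi$ or $0$, and $\varphi'$ equals $\psi'$ or $0$. This follows from the remark after \eqref{eq:gamma}. So implicit differentiation and Lemma~\ref{lem:tree} give $D^2\gamma(f)(\varphi,\varphi')\lesssim1$. With the derivatives of $F$ taken at $f-\gamma(f)$, we have
\[
D^2\hF(f)(\varphi,\varphi')=D^2F(\varphi-\dot\gamma,\varphi'-\dot\gamma')-DF(1)\,D^2\gamma(f)(\varphi,\varphi').
\]
The last term is $\lesssim\theta^\ell$. In the first, replace $F$ by $F_*$ and the base point by $g_f$. By Lemma~\ref{lem:F} and \eqref{eq:gamma}, the error is $\lesssim\theta^\ell(\theta^h+e^{-cn})e^{2\zeta n}\lesssim\theta^\ell$. The terms containing $\dot\gamma$ or $\dot\gamma'$ are $\lesssim\theta^{\ell-r}$, by \eqref{eq:constants} and Lemma~\ref{lem:F}. Since $\Delta+s\le\ell-r$, inequality \eqref{eq:large} gives
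\[
|D^2\hF(f)(\varphi,\varphi')|\ge\theta^\ell
\]
for large $n$. This is the second condition in \eqref{eq:degenerate}.

So for infinitely many $n$, some $n$-datum of one fixed model is $\zeta$-degenerate at $f$. Thus $f$ does not have Property~\textbf B. \qed

\appendix
\section{Locking criterion}

\begin{lemma}\label{lem:lock}
Suppose that $f$ has Property~\textbf A, and that $K=\supp\mu$ is a hyperbolic periodic orbit or a hyperbolic equilibrium. Then $f$ has the locking property.
\end{lemma}

\begin{proof}
By (F3), it suffices to show that $\cA=K$. Suppose that $x\in\cA\setminus K$. By hyperbolicity there is $r_0<\dist(x,K)$ such that an orbit of $\cA$ that stays $2r_0$-close to $K$ during $[-t,t]$ is within $Ce^{-ct}$ of $K$ at time $0$. For small $\delta$, choose $t_\delta=O(\log(1/\delta))$ so that this distance is at most $\delta$.

By chain recurrence, there is a periodic pseudo-orbit through $x$ whose segments have durations in $[1,2]$ and whose jumps are as small as we like. We take the jumps so small that every portion of duration $2t_\delta$ stays $\delta$-close to an orbit of $\cA$.

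Consider a stay in the $r_0$-neighborhood of $K$ that lasts longer than $2t_\delta+10$. Within time $t_\delta+2$ of each of its ends, there is a junction that is $2\delta$-close to $K$. Replace the part between these two junctions by a segment of $K$ of bounded duration, at least $1$. Doing this for all long stays gives a $(3\delta,1)$-pseudo-orbit that is at distance at least $r_0$ from $K$ at some moment in every time interval of length $Ct_\delta$. The average of $\dist(\cdot,K)$ along it is at least $c/t_\delta$. For small $\delta$, this contradicts Property~\textbf A.
\end{proof}

\end{document}
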